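\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[The $L^p$ multiplier problem]{Undecidability and Intractability of the $L^p$ Fourier Multiplier Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
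The Fourier multipliers of $L^p$ have simple descriptions when $p=1$ and $p=2$, and it is an old problem to find one for any other $1<p<\infty$. We show that this problem has no effective solution. For each rational $p\ne2$ in $(1,\infty)$, no algorithm decides whether a finite linear combination of translations, with algebraic data, has norm less than one on $L^p(\R)$. Boundedness on $L^p$ is also undecidable, within an explicit family of continuous symbols. Moreover, it is NP-hard to estimate the multiplier norm of a trigonometric polynomial of degree $N$ within any constant factor, and the factor $N^{c/\log\log N}$ is out of reach unless satisfiability can be decided in time $2^{O(s^\delta)}$ for every $\delta>0$. Thus, unless $\mathrm P=\mathrm{NP}$, no multiplier theorem whose hypothesis can be evaluated in polynomial time admits a converse. The proofs rest on a sharp convolution inequality whose extremizers are exact covers.
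\end{abstract}

\maketitle

\section{Introduction}

To a bounded measurable function $\sigma$ on $\R^n$ one associates the operator
\[
T_\sigma f(x)=\int_{\R^n}\sigma(\xi)\widehat f(\xi)e^{2\pi ix\cdot\xi}\,d\xi ,
\]
initially defined on Schwartz functions. We write $\|\sigma\|_{M_p}$ for its norm on $L^p(\R^n)$, and $M_p$ for the space of symbols for which this norm is finite. One has $M_p=M_{p'}$ isometrically and $M_2=L^\infty$, while $M_1$ consists of the Fourier transforms of finite measures \cite{Hor}. For the remaining exponents $M_p$ can be identified with a dual space \cite{FT}, but no usable criterion for membership is known.

The theory has therefore concentrated on sufficient conditions. The theorems of Marcinkiewicz \cite{Marc} and H\"ormander \cite{Hor} were sharpened by Calder\'on and Torchinsky \cite{CT}, Coifman, Rubio de Francia and Semmes \cite{CRS}, Carbery and Seeger \cite{CS}, and Grafakos and Slav\'ikov\'a \cite{GS}, among others. Our starting point is a theorem of Grafakos, Masty\l o and Slav\'ikov\'a \cite{GMS}: if $|\frac1p-\frac12|<s_1\le\dots\le s_n<1$, then
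\begin{equation}\label{E:GMS}
\|\sigma\|_{M_p}\lesssim\sup_{j_1,\dots,j_n\in\Z}\Big\|\prod_{i=1}^n(I-\partial_i^2)^{\frac{s_i}2}\big[\widehat\Psi(\xi)\,\sigma(2^{j_1}\xi_1,\dots,2^{j_n}\xi_n)\big]\Big\|_{\Lambda}.
\end{equation}
Here $\widehat\Psi$ is a bump of product type and $\Lambda$ is a Lorentz space which, up to a power of the logarithm, is locally the largest rearrangement-invariant space that can be used.

Such results are optimal within a prescribed family of conditions. The natural goal of this line of work is a condition that is optimal among all conditions, that is, necessary as well as sufficient. For radial symbols one was found by Heo, Nazarov and Seeger \cite{HNS} when $n\ge4$ and $1<p<\frac{2n-2}{n+1}$. We show that for general symbols, already on the line, the goal cannot be reached by any effective condition. Our first main result is the following.

\begin{Theorem}\label{T:undecidable}
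Let $p\in(1,\infty)\setminus\{2\}$ be rational. There is no algorithm which, given finitely many algebraic numbers $c_l\in\C$ and $a_l\in\R$, decides whether the symbol
\[
\sigma(\xi)=\sum_lc_l\,e^{2\pi ia_l\xi},\qquad\xi\in\R,
\]
satisfies $\|\sigma\|_{M_p}<1$. The same holds for $\Z^n$-periodic trigonometric polynomials with algebraic coefficients, where $n$ depends only on $p$ \textup(one may take $n=16$ for $p=4$\textup).
\end{Theorem}

For $p=1$ the norm equals $\sum|c_l|$, the $a_l$ being distinct. For $p=2$ it is the maximum of the modulus of a polynomial on a torus. In both cases the question is decidable by Tarski's theorem \cite{Tar}. So the two classical exponents are the only rational $p\in[1,\infty)$ for which it is decidable. The theorem concerns exact constants, but it passes to boundedness, in the form of an endpoint question.

\begin{Corollary}\label{C:endpoint}
Let $p$ be as above. There is an explicit sequence of continuous, compactly supported symbols $\sigma_1,\sigma_2,\dots$ on $\R$, given by \eqref{E:sigmaW}, which are smooth away from the origin and belong to $M_s$ whenever $|\frac1s-\frac12|<|\frac1p-\frac12|$, such that no algorithm decides for which $i$ one has $\sigma_i\in M_p$.
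\end{Corollary}

A characterization is usually an equivalence of norms rather than an identity, and the multiplier norm of a trigonometric polynomial can be approximated by exhaustive search. Our second main result says that even its order of magnitude is hard to find. Let $\cP_N$ be the set of polynomials $\sum_{|l|\le N}c_le^{2\pi il\xi}$ with $c_l\in\Z+i\Z$ and $|c_l|\le N$. We say that an algorithm \emph{estimates the norm within a factor $F(N)$} if, for all large $N$ and all $P\in\cP_N$, it produces in time $N^{O(1)}$ a number between $\|P\|_{M_p}$ and $F(N)\|P\|_{M_p}$.

\begin{Theorem}\label{T:hard}
Let $p\in(1,\infty)\setminus\{2\}$ be rational.

\textup{(a)} If some algorithm estimates the norm within a constant factor, then $\mathrm P=\mathrm{NP}$.

\textup{(b)} For every $\delta>0$ there is $c>0$ with the following property. If some algorithm estimates the norm within the factor $N^{c/\log\log N}$, then satisfiability of $3$-CNF formulas of length $s$ can be decided in time $2^{O(s^\delta)}$.
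\end{Theorem}

To express this in the language of \eqref{E:GMS}, fix a smooth function $\vartheta$ with compact support in $(1/2,4)$ that equals $1$ on $[1,3]$, and put
\[
\sigma_P(\xi)=P(\xi_1)\,\vartheta(\xi_1)\cdots\vartheta(\xi_n).
\]
Call a functional $\cK$ on symbols \emph{tractable} if $\cK(\sigma_P)$ can be computed for $P\in\cP_N$, up to a constant factor, in time $N^{O(1)}$. Nothing else is assumed about its form. It may involve derivatives, rearrangements, mixed norms, wave packet expansions, or testing on polynomially many functions.

\begin{Corollary}\label{C:converse}
Let $p$ be as above, and let $\cK$ be a tractable functional such that $\|\sigma\|_{M_p}\lesssim\cK(\sigma)$ for all $\sigma$ on $\R^n$. Set
\[
\mathcal L(N)=\max\big\{\cK(\sigma_P)/\|\sigma_P\|_{M_p}:\ 0\ne P\in\cP_N\big\}.
\]
If $\mathrm P\ne\mathrm{NP}$, then $\mathcal L$ is unbounded. If for some $\delta>0$ satisfiability cannot be decided in time $2^{O(s^\delta)}$, then $\mathcal L(N)\ge N^{c/\log\log N}$ for some $c>0$ and infinitely many $N$.
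\end{Corollary}

Thus every tractable multiplier theorem loses more than any power of the logarithm, even at a single scale. The hypothesis of the last assertion is much weaker than the Satisfiability Hypothesis of Stearns and Hunt; see \cite{SH} for the present status of such assumptions. We have not been able to replace the loss by a power of $N$, which would amount to a positive number of derivatives.

\begin{Conjecture}
For every $\cK$ as in Corollary~\ref{C:converse} there is $c>0$ such that $\mathcal L(N)\ge N^c$ for infinitely many $N$.
\end{Conjecture}

The closest earlier results concern arbitrary matrices. Hendrickx and Olshevsky \cite{HO} showed that their norms on $\ell^p$ are NP-hard to compute. Bhaskara and Vijayaraghavan \cite{BV} extended this to all constant factors by taking tensor powers, as we do in Section~\ref{S:tensor}. These reductions write a graph into the entries of the matrix, a freedom that translation invariance removes. Norms of some special circulant matrices are studied in \cite{BKMM}. Computability of convolution norms on $\ell^2$ of nonabelian groups is treated in \cite{FNT,Gol}; there the difficulty comes from the group. Undecidable inequalities occur in graph theory \cite{HN}, and the idea of encoding tilings in the minimizers of a translation-invariant energy is familiar from mathematical physics \cite{CPW}.

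Both theorems come from one construction. Given a family of finite sets, called tiles, we build a convolution operator that gathers functions of constant modulus from the points of a tile and focuses them into a spike on top of a slowly varying background. Since $\ell^2$ norms dominate $\ell^p$ norms for $p>2$, it is wasteful for a point to serve two tiles. Because of the background, it is also wasteful for a point to serve none. The norm therefore detects whether the tiles form an exact cover.

We write $\Z_k=\Z/k\Z$ and $\omega_k=e^{2\pi i/k}$. In the proofs, the constants $c,C$ and those implicit in $\lesssim$ and $\approx$ depend only on $p$ and on fixed auxiliary data such as $\vartheta$. They never depend on the tiles or on the prime $Q$ introduced below.

\section{Background material}

If $K$ is a finitely supported measure on a discrete abelian group or on $\R^n$, we denote by $\|K\|_{CV_p}$ the norm of $f\mapsto K*f$ on $L^p$. In this section $1\le p<\infty$. The following facts are standard in transference theory; compare \cite{CW,Jod}.

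\begin{Lemma}\label{L:transfer}
Let $\Gamma$ be a discrete abelian group and let all kernels be finitely supported.

\textup{(i)} Let $\pi$ be a homomorphism of $\Gamma$ into a discrete abelian group or into $\R^n$, and let $\pi_*K=\sum_\gamma K(\gamma)\delta_{\pi(\gamma)}$. Then $\|\pi_*K\|_{CV_p}\le\|K\|_{CV_p}$, with equality if $\pi$ is injective.

\textup{(ii)} $\|K_1\otimes K_2\|_{CV_p}=\|K_1\|_{CV_p}\|K_2\|_{CV_p}$.

\textup{(iii)} If $K$ is defined on $\Gamma\times\Z_Q$, then the kernel
\[
\widetilde K(\gamma,x)=(1-|x|/Q)_+\,K(\gamma,x\bmod Q)
\]
on $\Gamma\times\Z$ satisfies $\|\widetilde K\|_{CV_p}=\|K\|_{CV_p}$.
\end{Lemma}

\begin{proof}
The inequality in (i) is the transference principle of \cite{CW}, applied to the action of $\Gamma$ by translations. For the equality, test on $\sum_\gamma f(\gamma)\chi_{\pi(\gamma)+U}$, where $f$ is finitely supported and $U$ is a small neighborhood of zero. Part (ii) follows from Fubini's theorem and from testing on tensor products.

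In (iii), $K$ is the image of $\widetilde K$ under reduction modulo $Q$, which gives one inequality. For the other, partition $\Z$ into intervals of $Q$ integers, identify each with $\Z_Q$, and convolve with $K$ on each separately. This operator has norm $\|K\|_{CV_p}$. There are $Q$ such partitions, and $x,x'$ share an interval in exactly $(Q-|x-x'|)_+$ of them. Hence the average of these operators is convolution with $\widetilde K$.
\end{proof}

By (i), the $M_p$ norm of a trigonometric polynomial on $\R^n$ equals the $CV_p$ norm of its coefficients on $\Z^n$.

\begin{Lemma}\label{L:power}
Let $P$ be a trigonometric polynomial in $n$ variables, of degree at most $R\ge1$ in each. For $t\ge1$ put $b=4ntR$ and
\[
P_t(\xi)=\prod_{i=0}^{t-1}P\big(b^{ni}\xi,b^{ni+1}\xi,\dots,b^{ni+n-1}\xi\big),\qquad\xi\in\R .
\]
Then $P_t$ has degree at most $b^{nt}$, each of its nonzero coefficients is a product of $t$ coefficients of $P$, and
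$\frac12\|P\|_{M_p}^t\le\|P_t\|_{M_p}\le\|P\|_{M_p}^t$.
\end{Lemma}

\begin{proof}
Let $K$ be the kernel of $P^{\otimes t}$ on $\Z^{nt}$ and let $\pi(x)=\sum_ix_ib^{i-1}$. The kernel of $P_t$ is $\pi_*K$, and $\pi$ is injective on every cube $S$ with $b$ lattice points on a side. Only the lower bound needs proof. If $S'$ is the concentric cube with $b-2R$ points on a side, then $K*f=[\pi_*K*\pi_*(f\chi_S)]\circ\pi$ on $S'$. So
\[
\|K*f\|_{\ell^p(S')}^p\le\|P_t\|_{M_p}^p\|f\|_{\ell^p(S)}^p .
\]
Sum over all translates of $S$ and use $(1-2R/b)^{nt}\ge1/2$.
\end{proof}

\begin{Lemma}\label{L:local}
For trigonometric polynomials in one variable,
$\|\sigma_P\|_{M_p}\approx\|\vartheta P\|_{M_p}\approx\|P\|_{M_p}$.
\end{Lemma}

\begin{proof}
Only $\|P\|_{M_p}\lesssim\|\vartheta P\|_{M_p}$ is not immediate. Choose a Schwartz function $\varphi$ with $\widehat\varphi$ supported in $[1,3]$ and $\sum_l|\widehat\varphi(\xi+l)|^2=1$. The map $Ua=\sum_la_l\varphi(\cdot-l)$ is bounded from $\ell^s$ to $L^s$ for all $1\le s\le\infty$, and $U^*T_{\vartheta P}U$ is the convolution on $\Z$ with symbol $P$.
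\end{proof}

We use two combinatorial results. Let $\mathbf e_1,\mathbf e_2$ be the unit vectors of $\Z^2$. A set $\cW$ of \emph{Wang tiles} is a finite set of indices $j$, each carrying four colors $c_j^{\iota,\pm}$, $\iota=1,2$. It \emph{tiles the plane} if there is a map $x\mapsto j(x)$ on $\Z^2$ with $c^{\iota,+}_{j(x)}=c^{\iota,-}_{j(x+\mathbf e_\iota)}$ for all $x$ and $\iota$. By compactness, this is the case as soon as every finite square can be tiled.

\begin{Theorem}[Berger \cite{Ber}]\label{T:Berger}
No algorithm decides whether a given set of Wang tiles tiles the plane.
\end{Theorem}

A \emph{triple system of order $m$} is a family of three-element subsets of $\{1,\dots,3m\}$ in which each point belongs to at most three members. It is \emph{perfect} if it has $m$ disjoint members.

\begin{Theorem}[Petrank \cite{Pet}]\label{T:Petrank}
There are $\delta_0>0$ and a polynomial time map from $3$-CNF formulas to triple systems with the following property. Satisfiable formulas go to perfect systems. Unsatisfiable formulas go to \emph{deficient} systems, meaning those in which every disjoint subfamily has at most $(1-\delta_0)m$ members.
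\end{Theorem}

\section{Preliminary results}

By duality we assume from now on that $p>2$; it need not be rational unless we say so. Let $q$ be the least even integer with $q\ge p$, and set
\[
\rho=p/2,\qquad\ve_0=\min\{1,p-2\},\qquad\ve=\ve_0/(2p^2).
\]
The function $W(z)=|z|^p$ is twice continuously differentiable on $\C=\R^2$, and
\begin{equation}\label{E:hessian}
|\nabla^2W(z)-\nabla^2W(z')|\lesssim|z-z'|^{\ve_0}(|z|+|z'|)^{p-2-\ve_0}.
\end{equation}
Let $Q\ge5$ be a prime and let $\zeta$ be uniformly distributed on the $Q$th roots of unity. For $A\in\C$ and $v\ge0$ define
\[
\Phi_A(v)=\max_{|z|^2=v}\E|A+\zeta z|^p-|A|^p,\qquad H=\tfrac12\max_{|z|=1}\E|1+\zeta z|^p ,
\]
and fix a point $z_*$ at which the last maximum is attained. Note that $1<H\le2^{p-1}$, $\Phi_A(0)=0$ and $\Phi_1(1)=2H-1$.

\begin{Lemma}\label{L:Phi}
There are $c_0>0$ and $Q_0$, depending only on $p$, such that the following hold for $Q\ge Q_0$, with $a=|A|^2$.

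\textup{(i)} The function $v\mapsto\Phi_A(v)-c_0(a+v)^\rho$ is convex on $[0,\infty)$. In particular $\Phi_A$ is convex and superadditive.

\textup{(ii)} $a^\rho+\Phi_A(v)\le2H\big(\frac{a+v}2\big)^\rho$.

\textup{(iii)} If $|A|,|A'|\le3$ and $v\le2$, then $|\Phi_A(v)-\Phi_{A'}(v)|\lesssim v|A-A'|^{\ve_0}$.
\end{Lemma}

\begin{proof}
(i) Since $\Phi_0(v)=v^\rho$, we may assume by homogeneity that $A=1$. Let $m_s(v)$ be the mean of $|1+z|^s$ over the circle $|z|^2=v$. For $s>0$ the Laplacian of $|1+z|^s$ is the locally integrable function $s^2|1+z|^{s-2}$, so Green's formula gives
\[
m_s'(v)=\frac{s^2}{4\pi v}\int_{|z|^2<v}|1+z|^{s-2}\,dz=\frac{s^2}4\int_0^1m_{s-2}(uv)\,du .
\]
As $|1+z|^2\approx1+v$ on a fixed portion of the disc, $m_{p-2}'(v)\gtrsim(1+v)^{\rho-2}$. Hence
\[
m_p''(v)=\frac{p^2}4\int_0^1u\,m_{p-2}'(uv)\,du\gtrsim(1+v)^{\rho-2}.
\]

For $|w|=1$ put $F_w(v)=\E|1+\sqrt v\,w\zeta|^p$. We claim that $(F_w''-m_p'')/(1+v)^{\rho-2}$ tends to zero as $Q\to\infty$, uniformly in $v>0$ and $w$. For $v\le1/4$ use the expansion $|1+z|^p=\sum\binom\rho i\binom\rho jz^i\bar z^j$. Only terms with $i+j\ge Q$ contribute to $F_w-m_p$, so $|F_w''-m_p''|\lesssim\sum_{i\ge Q}i^32^{-i}$. For $v\ge1/4$ we have, with $u=v^{-1/2}$,
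\[
\partial_v^2\,W(1+\sqrt v\,w)=\tfrac14v^{\rho-2}\big(\nabla^2W(u+w)[w,w]-\nabla W(u+w)[w]\big).
\]
The last factor is uniformly continuous on $\{0\le u\le2,\ |w|=1\}$, so its Riemann sums in $w$ converge uniformly. This proves the claim. Thus every $F_w-c_0(1+v)^\rho$ is convex for large $Q$, and so is the maximum over $w$.

(ii) If $|z|^2=v$, then $|A+\zeta z|^2=(a+v)(1+\kappa\operatorname{Re}(w\zeta))$ with $|w|=1$ and $0\le\kappa\le1$. The function $\kappa\mapsto\E(1+\kappa\operatorname{Re}(w\zeta))^\rho$ is convex and has zero derivative at $0$. So it is at most its value at $1$, which is $2^{-\rho}\E|1+w\zeta|^p\le2^{1-\rho}H$.

(iii) Since $\E\zeta=0$, Taylor's formula gives
\[
\E|A+\zeta z|^p-|A|^p=\E\int_0^1(1-u)\nabla^2W(A+u\zeta z)[\zeta z,\zeta z]\,du ,
\]
and \eqref{E:hessian} applies.
\end{proof}

We always take $Q\ge Q_0$, enlarging $Q_0$ when needed. In the next lemma, part (i) will force each point to be covered exactly once. Part (ii) will force each tile to be used entirely or not at all.

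\begin{Lemma}\label{L:deficit}
Let $A\in\C$ and $a=|A|^2$.

\textup{(i)} Let $(v_e)$ be finitely many nonnegative numbers with sum $s$ and maximum $v_*$ \textup(zero for the empty family\textup), and put $u=|v_*-a|+s-v_*$. Then
\[
(H-1)a^\rho+Hs^\rho-\sum_e\Phi_A(v_e)\gtrsim(a+s)^{\rho-2}u^2+(a+s)^{\rho-1}(s-v_*).
\]

\textup{(ii)} Let $v_1,\dots,v_k\ge0$ have mean $\bar v$, and put $\Delta=\frac1k\sum_\nu\Phi_A(v_\nu)-\Phi_A(\bar v)$. Then $\Delta\ge0$. If $a>0$ and all $v_\nu\le2a$, then
$\Delta\gtrsim k^{-1}a^{\rho-2}\max_{\nu,\nu'}|v_\nu-v_{\nu'}|^2$.
\end{Lemma}

\begin{proof}
Part (ii) follows from Lemma~\ref{L:Phi}(i), Jensen's inequality and Taylor's formula. For (i), Lemma~\ref{L:Phi}(ii) and the strict convexity of $v^\rho$ give
\[
(H-1)a^\rho+Hs^\rho-\Phi_A(s)\gtrsim(a+s)^{\rho-2}(s-a)^2 .
\]
This settles the case $s=0$. For $s>0$ let $\phi(v)=(a+v)^\rho-a^\rho$. The function $\Phi_A-c_0\phi$ is superadditive, and $\phi(v)/v=\rho\int_0^1(a+tv)^{\rho-1}dt$ is increasing. Therefore
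\[
\Phi_A(s)-\sum_e\Phi_A(v_e)\ge c_0s\Big(\frac{\phi(s)}s-\frac{\phi(v_*)}{v_*}\Big)\gtrsim(a+s)^{\rho-2}s(s-v_*).
\]
Finally, $(s-a)^2+s(s-v_*)$ dominates a multiple of $u^2$, because $u\le|s-a|+2(s-v_*)$. It also dominates a multiple of $(a+s)(s-v_*)$, as one sees by treating $s\ge a/2$ and $s<a/2$ separately.
\end{proof}

Call a complex random variable \emph{balanced} if it is bounded and its law is invariant under multiplication by $\omega_Q$. Balanced variables have mean zero, and their radial truncations are balanced. We need Rosenthal's inequality \cite{Ros} under limited independence.

\begin{Lemma}\label{L:Rosenthal}
Let $(g_j)$ be finitely many balanced variables, any $q$ of which are independent. For $2\le s\le p$,
\[
\E\Big|\sum_jg_j\Big|^s\lesssim\Big(\sum_j\E|g_j|^2\Big)^{s/2}+\sum_j\E|g_j|^s .
\]
\end{Lemma}

\begin{proof}
Normalize the right-hand side to be $1$. Let $g_j'=g_j\chi_{\{|g_j|\le1\}}$ and $g_j''=g_j-g_j'$. In the expansion of $\E|\sum g_j'|^q$, terms in which some index occurs only once vanish. Every other pattern of coincidences among the indices contributes at most a power of $\sum\E|g_j|^2\le1$. So $\E|\sum g_j'|^q\lesssim1$.

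Let $n_j$ be the number of $i\ne j$ with $|g_i|>1$. Then $|\sum g_j''|^s\le\sum_j(1+n_j)^{q-1}|g_j|^s$. Since $\sum_i\mathbb P(|g_i|>1)\le1$, expanding again shows that the conditional expectation of $(1+n_j)^{q-1}$ given $g_j$ is bounded.
\end{proof}

The last lemma of this section says that small or rare perturbations of a constant contribute almost additively to the $p$th moment.

\begin{Lemma}\label{L:additive}
Let $|A|\le3$ and let $(g_j)$ be finitely many balanced variables, any $q+1$ of which are independent. If $\sum_j\E(|g_j|^2+|g_j|^p)\le\Theta\le1$, then
\[
\E\Big|A+\sum_jg_j\Big|^p=|A|^p+\sum_j\big(\E|A+g_j|^p-|A|^p\big)+O(\Theta^{1+\ve}).
\]
\end{Lemma}

\begin{proof}
Let $F(z)$ be $|A+z|^p$ minus its Taylor polynomial of degree two at $0$. For that polynomial the identity holds without error, by pairwise independence. Put $G(z)=F(z)/z$, $G(0)=0$ and $X=\sum g_j$. We must bound the expectation of
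\[
F(X)-\sum_jF(g_j)=\sum_jg_j\big(G(X)-G(g_j)\big).
\]
By \eqref{E:hessian},
\[
|G(z)|\lesssim|z|^{1+\ve_0}+|z|^{p-1},\qquad|\nabla G(z)|\lesssim1+|z|^{p-2}.
\]
Let $\tau=\Theta^{1/(2p)}$, and split the factor $g_j$ into $g_j'=g_j\chi_{\{|g_j|\le\tau\}}$ and $g_j''=g_j-g_j'$.

Lemma~\ref{L:Rosenthal}, applied conditionally, gives $\E(|X-g_j|^p\mid g_j)\lesssim\Theta$. Hence
\[
\sum_j\E|g_j''|\,|G(X)-G(g_j)|\lesssim\Theta^{1/p}\sum_j\E|g_j''|(1+|g_j|^{p-2})\le\frac{\Theta^{1+1/p}}\tau=\tau\Theta .
\]
Next, $\sum_j\E|g_j'G(g_j)|\lesssim\tau^{\ve_0}\Theta$. Finally let $S=\sum g_j'$. For $s\in\{2+\ve_0,p\}$, Lemma~\ref{L:Rosenthal} gives $\E|X|^s\lesssim\Theta$ and $\E|S|^s\lesssim\Theta^{s/2}+\tau^{s-2}\Theta\lesssim\tau^{\ve_0}\Theta$. By H\"older's inequality, $\E|S\,G(X)|\lesssim\tau^{\ve_0/p}\Theta=\Theta^{1+\ve}$.
\end{proof}

\section{The multiplier of a system of tiles}\label{S:model}

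Let $d\in\{0,2\}$ and $k,L\ge2$. Elements of $\Z^d$ are called \emph{sites}, and elements of $\cY=\Z^d\times\{1,\dots,L\}$ are called \emph{points}. A \emph{system of tiles} assigns to each $j\in\{1,\dots,J\}$ a list of $k$ distinct points $(h_{j\nu},l_{j\nu})$, $\nu\in\Z_k$. An \emph{incidence} is a triple $e=(x,j,\nu)$ with $x\in\Z^d$. It is \emph{located} at the site $x(e)=x$ and \emph{covers} the point $y=(x+h_{j\nu},l_{j\nu})$; we then write $e\to y$.

Fix a prime $Q>\max\{Q_0,2J,k,L\}$ and put
\[
\theta=\frac1{kQ},\qquad\lambda=\frac{\theta L}k .
\]
Give $\Omega=\Z_k\times\Z_Q^{2q+4}$ its uniform probability measure. For $(z,w)\in\Omega$ define
\[
\ell_a(w)=\sum_{i=0}^{2q+3}a^iw_i\in\Z_Q,\qquad\zeta_j=\omega_Q^{\ell_{2j-1}(w)},\qquad t_j=\ell_{2j}(w).
\]
By Vandermonde's formula, any $2q+4$ of the forms $\ell_1,\dots,\ell_{2J}$ are linearly independent. So each pair $(\zeta_j,t_j)$ is uniformly distributed, and any $q+2$ of these pairs are independent. This device is due to Joffe \cite{Jof}.

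For $\phi\in\ell^2(\Z_Q)$, with counting measure, set
\[
[\phi]_{j\nu}=k^{-1}\omega_k^{\nu z}\,\zeta_j\,\phi(t_j),\qquad\text{so that}\quad\|[\phi]_{j\nu}\|_{L^2(\Omega)}^2=\frac{\|\phi\|^2}{k^2Q}.
\]
These functions form the space $V_{j\nu}$ spanned by the characters $\omega_k^{\nu z}\zeta_j\omega_Q^{at_j}$, $a\in\Z_Q$. All these characters are distinct and nontrivial, so the spaces $V_{j\nu}$ are orthogonal to each other and to the constants. Let $U_{j\nu}$ be the operator that multiplies the $a$th character of $V_{j\nu}$ by $\omega_Q^{-a^2}$ and annihilates $V_{j\nu}^\perp$. Then $[\delta_0]_{j\nu}=U_{j\nu}G_{j\nu}$, where
\[
G_{j\nu}=\frac1{kQ}\,\omega_k^{\nu z}\zeta_j\sum_{a\in\Z_Q}\omega_Q^{a^2+at_j}.
\]
By the formula for Gauss sums, $G_{j\nu}$ has constant modulus $(k^2Q)^{-1/2}$.

We regard a function $f$ on $\Gamma=\Z^d\times\Z_{L+1}\times\Omega$ as a family of functions $f(x,u)$ on $\Omega$. Let $\mu$ be the uniform probability measure on $\{0,1\}^d$, and define
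\begin{equation}\label{E:T}
Tf(x,u)=\alpha\sum_h\mu(h)\,\E f(x-h,u)+\beta\sum_{j,\nu}U_{j\nu}f(x+h_{j\nu},u+l_{j\nu}),
\end{equation}
where
\[
\alpha^{-p}=1+(H-1)\lambda,\qquad\beta^{-p}=H(k^2Q)^{\rho-1}.
\]
This is a convolution with a finitely supported kernel, and its symbol is bounded by $\max\{\alpha,\beta\}<1$. Apply Lemma~\ref{L:transfer}(iii) to each finite cyclic factor of $\Gamma$. We obtain a trigonometric polynomial $P$ in $n=d+2q+6$ variables, of degree less than $Q$ in each, such that
\begin{equation}\label{E:P}
\|P\|_{M_p}=\|T\|_{L^p(\Gamma)\to L^p(\Gamma)},\qquad\|P\|_{M_2}<1 .
\end{equation}

A \emph{configuration} consists of a function $B\colon\Z^d\to\C$ and vectors $\phi_e\in\ell^2(\Z_Q)$ indexed by the incidences, with only finitely many $B(x)$ and $\phi_e$ nonzero. We associate with it
\begin{gather*}
A=\mu*B,\qquad v_e=\|\phi_e\|^2,\qquad s_y=\sum_{e\to y}v_e,\\
\bar v_{x,j}=\frac1k\sum_\nu v_{x,j,\nu},\qquad g_{x,j}=\sum_\nu[\phi_{x,j,\nu}]_{j\nu},\qquad\cO(x)=\E\Big|A(x)+\sum_jg_{x,j}\Big|^p .
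\end{gather*}
Its \emph{output} and \emph{input} are
\[
\cO=\sum_x\cO(x),\qquad\cI=\big(1+(H-1)\lambda\big)\sum_x|B(x)|^p+\frac{H\theta}k\sum_ys_y^\rho .
\]
Suppose that finitely many pairs $(x,j)$ are chosen so that the corresponding translates of the tiles are disjoint. Put $\phi_{x,j,\nu}=z_*\delta_0$ for these pairs and all $\nu$, put $\phi_e=0$ otherwise, and let $B$ be arbitrary. We call such a configuration a \emph{packing}. For the chosen pairs $g_{x,j}=z_*\zeta_j\chi_{\{z=0,\,t_j=0\}}$, and so
\begin{equation}\label{E:spike}
\E|1+g_{x,j}|^p=1+(2H-1)\theta .
\end{equation}

\begin{Prop}\label{P:ratio}
We have $\|P\|_{M_p}^p\le\sup\cO/\cI$, the supremum being over nonzero configurations. Moreover, $\|P\|_{M_p}^p\ge\cO/\cI$ for every nonzero packing.
\end{Prop}

\begin{proof}
Let $\Pi_0=\E$, and let $\Pi_l$ be the orthogonal projection onto the sum of the $V_{j\nu}$ with $l_{j\nu}=l$. Given a finitely supported $f$ and $u\in\Z_{L+1}$, define a configuration by
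\[
B(x)=\alpha\E f(x,u),\qquad[\phi_{x,j,\nu}]_{j\nu}=\beta U_{j\nu}f(x+h_{j\nu},u+l_{j\nu}).
\]
Its output is $\sum_x\|Tf(x,u)\|_{L^p(\Omega)}^p$. The incidences covering $(x,l)$ correspond bijectively to the pairs $(j,\nu)$ with $l_{j\nu}=l$. Hence $s_{(x,l)}=k^2Q\beta^2\|\Pi_lf(x,u+l)\|_{L^2}^2$, and the input equals $\sum_x\sum_{l=0}^L\|\Pi_lf(x,u+l)\|_{L^2}^p$. Since $p>2$, the sum of the inputs over $u$ is
\[
\sum_{x,u}\sum_{l=0}^L\|\Pi_lf(x,u)\|_{L^2}^p\le\sum_{x,u}\|f(x,u)\|_{L^2}^p\le\|f\|_{L^p(\Gamma)}^p .
\]
This proves the first assertion.

Given a packing, let $f(x,0)$ be the constant $B(x)/\alpha$. If the point $(x,l)$ is covered by an incidence $(x',j,\nu)$ of a chosen pair, let $f(x,l)=z_*G_{j\nu}/\beta$. Put $f(x,l)=0$ otherwise. Each $f(x,u)$ has constant modulus, and $\|f\|_{L^p(\Gamma)}^p=\cI$, while $\sum_x\|Tf(x,0)\|_{L^p(\Omega)}^p=\cO$.
\end{proof}

The interaction between different tiles at one site is controlled by
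\[
X(x)=\cO(x)-|A(x)|^p-\theta\sum_j\Phi_{A(x)}(\bar v_{x,j}).
\]

\begin{Lemma}\label{L:site}
Suppose that $|A(x)|\le1$.

\textup{(i)} If $Q^{-1}\sum_j(\bar v_{x,j}+\bar v_{x,j}^{\,\rho})\le\Theta\le1$, then $X(x)\le C\Theta^{1+\ve}$.

\textup{(ii)} If $\sum_j\bar v_{x,j}\le2$, then $X(x)\le CQ^{-\ve}\theta\sum_{j\ne j_0}\bar v_{x,j}$ for every $j_0$.
\end{Lemma}

\begin{proof}
We drop $x$ from the notation. We have $g_j=\zeta_j\gamma_j(z,t_j)$, where $\sum_{z,t}|\gamma_j(z,t)|^2=\bar v_j$ by Parseval's identity on $\Z_k$. Superadditivity gives
\begin{equation}\label{E:atoms}
\E\,\Phi_A(|g_j|^2)=\theta\sum_{z,t}\Phi_A(|\gamma_j(z,t)|^2)\le\theta\,\Phi_A(\bar v_j).
\end{equation}
Fix $z$ and write $\E_w$ for the average in $w$. The $g_j$ are then balanced, $\E_w|g_j|^s\le\bar v_j^{s/2}/Q$ for $s\ge2$, and
\begin{equation}\label{E:one}
\E_w|Z+g_j|^p-|Z|^p\le\E_w\Phi_Z(|g_j|^2)\qquad\text{for every }Z\in\C .
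\end{equation}
Part (i) follows from Lemma~\ref{L:additive}, \eqref{E:one} and \eqref{E:atoms}.

In (ii) we have $|g_j|\le\sqrt2$, and $V(z)=\sum_{j\ne j_0}\E_w|g_j|^2\le2/Q$. Condition also on $(\zeta_{j_0},t_{j_0})$. The other pairs keep their laws, and any $q+1$ of them remain independent. Apply Lemma~\ref{L:additive} with $Z=A+g_{j_0}$ in place of $A$, then \eqref{E:one}, and then Lemma~\ref{L:Phi}(iii). This bounds the conditional expectation of $|A+\sum g_j|^p$ by
\[
|A+g_{j_0}|^p+\sum_{j\ne j_0}\E_w\Phi_A(|g_j|^2)+C\big(|g_{j_0}|^{\ve_0}+Q^{-\ve}\big)V(z).
\]
Average over $(\zeta_{j_0},t_{j_0})$, using \eqref{E:one} and $\E_w|g_{j_0}|^{\ve_0}\le(2/Q)^{\ve_0/2}$. Then average over $z$, using \eqref{E:atoms} and $\E V=\theta\sum_{j\ne j_0}\bar v_j$.
\end{proof}

In both remaining sections we use the nonnegative quantities
\[
\Delta_{x,j}=\frac1k\sum_\nu\Phi_{A(x)}(v_{x,j,\nu})-\Phi_{A(x)}(\bar v_{x,j}).
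\]

\section{The core of the proof}\label{S:core}

Let $\cW=\{1,\dots,J\}$ be a set of Wang tiles, and write its colors as words in $\{0,1\}^r$, $r\ge1$. Take $d=2$ and $k=L=4r+1$, so that $\lambda=\theta$. Rename the numbers $1,\dots,L$ as $*$ and $(\iota,i,b)$, where $\iota\in\{1,2\}$, $1\le i\le r$ and $b\in\{0,1\}$. The $j$th tile consists of the point $(0,*)$ and, for all $\iota$ and $i$, the points
\[
\big(0,(\iota,i,c_j^{\iota,+}(i))\big),\qquad\big(-\mathbf e_\iota,(\iota,i,1-c_j^{\iota,-}(i))\big).
\]

We say that the point $(x,*)$ has the single site $x$. The two points $(x,(\iota,i,0))$ and $(x,(\iota,i,1))$ are called \emph{twins}, and have the two sites $x$ and $x+\mathbf e_\iota$. Let $\partial y$ be the set of sites of $y$. Every incidence covering $y$ is located in $\partial y$. A tile placed at either site of a pair of twins covers exactly one of them. Moreover,
\begin{equation}\label{E:match}
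\parbox{0.8\textwidth}{two tiles at neighboring sites have matching colors if and only if they cover different members of each pair of twins with these sites.}
\end{equation}
The set $\cY(x)=\{y:x\in\partial y\}$ has $2k-1$ points, and $\sum_{y\in\cY(x)}|\partial y|^{-1}=k$.

\begin{Theorem}\label{T:tiling}
There is a constant $C_0=C_0(p)$ such that the following holds if $Q^\ve\ge C_0k$. The polynomial $P$ of this system satisfies $\|P\|_{M_p}=1$ if $\cW$ tiles the plane, and $\|P\|_{M_p}<1$ otherwise.
\end{Theorem}

A set that does not tile the plane may still tile squares of enormous size. We therefore need the inequality $\cO\le\cI$ with no error term at all, and we obtain it by writing $\cI-\cO$ as at least a sum of nonnegative local terms. For a configuration, set
\begin{align*}
\eta(x)&=\max_{|x'-x|=1}|A(x')-A(x)|,\\
D_y&=\frac{H-1}{|\partial y|}\sum_{x\in\partial y}|A(x)|^p+Hs_y^\rho-\sum_{e\to y}\Phi_{A(x(e))}(v_e),\\
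E(x)&=2^{-p-2}\eta(x)^p+\frac\theta k\sum_{y\in\cY(x)}\frac{D_y}{|\partial y|}+\theta\sum_j\Delta_{x,j}-X(x).
\end{align*}

\begin{Lemma}\label{L:sum}
We have $\sum_xE(x)\le\cI-\cO$.
\end{Lemma}

\begin{proof}
On summation all terms containing $\Phi$ cancel, and
\[
\sum_xE(x)=2^{-p-2}\|\eta\|_{\ell^p}^p+\big(1+(H-1)\theta\big)\|A\|_{\ell^p}^p+\frac{H\theta}k\sum_ys_y^\rho-\cO .
\]
Write $\mu=\mu_1*\mu_2$ with $\mu_\iota=\frac12(\delta_0+\delta_{\mathbf e_\iota})$. For $\iota=1,2$, Clarkson's inequality gives
\begin{align*}
\|B\|_{\ell^p}^p-\|A\|_{\ell^p}^p&\ge\|B\|_{\ell^p}^p-\|\mu_\iota*B\|_{\ell^p}^p\\
&\ge2^{-p}\|B(\cdot+\mathbf e_\iota)-B\|_{\ell^p}^p\ge2^{-p}\|A(\cdot+\mathbf e_\iota)-A\|_{\ell^p}^p .
\end{align*}
Thus $2^{-p-2}\|\eta\|_{\ell^p}^p\le\|B\|_{\ell^p}^p-\|A\|_{\ell^p}^p$, and the lemma follows.
\end{proof}

Let $M(x)$ be the largest of the numbers $|A(x')|$, $|x'-x|\le1$, and $s_y^{1/2}$, $y\in\cY(x)$. We call $x$ \emph{regular} if $M=M(x)>0$ and the following hold.
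\begin{enumerate}
\item[(R1)] $|A(x')|^2\ge0.9M^2$ whenever $|x'-x|\le1$.
\item[(R2)] Each $y\in\cY(x)$ is covered by exactly one incidence with $v_e\ge0.9M^2$, called \emph{heavy}. All other incidences covering $y$ have $v_e\le0.1M^2$, and are called \emph{light}.
\item[(R3)] There is a tile $j(x)$ such that the heavy incidences located at $x$ are exactly $(x,j(x),\nu)$, $\nu\in\Z_k$.
\end{enumerate}

\begin{Lemma}\label{L:energy}
Let $C_0$ be large and $Q^\ve\ge C_0k$. Then $E(x)\ge0$ and $\cO(x)\lesssim M(x)^p$ for every $x$. If $x$ is not regular, then $E(x)\ge\theta^2M(x)^p$.
\end{Lemma}

\begin{proof}
If $M(x)=0$, then $E(x)=\cO(x)=0$. So by homogeneity let $M(x)=1$. Every incidence located at $x$ covers a point of $\cY(x)$, whence
\[
\sum_j\bar v_{x,j}\le\frac1k\sum_{y\in\cY(x)}s_y\le2 .
\]
By Lemma~\ref{L:site}(ii), $X(x)\le CQ^{-\ve}\theta$, and in particular $\cO(x)\lesssim1$. It remains to show that if $E(x)\le\theta^2$, then $x$ is regular and $E(x)\ge0$.

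\emph{Regularity.} Since $|D_y|\lesssim1$ on $\cY(x)$, the assumption gives $\eta(x)^p\lesssim\theta$. Hence $\eta(x)^{\ve_0}\lesssim Q^{-\ve}$. For $x'\in\partial y$, let $D_y^{x'}$ be defined as $D_y$, but with every value of $A$ replaced by $A(x')$. This is the nonnegative quantity of Lemma~\ref{L:deficit}(i). By Lemma~\ref{L:Phi}(iii), $|D_y-D_y^x|\lesssim Q^{-\ve}$, and therefore
\begin{equation}\label{E:small}
\frac1k\sum_{y\in\cY(x)}D_y^x+\sum_j\Delta_{x,j}\lesssim Q^{-\ve}\le\frac1{C_0k}.
\end{equation}

Let $a=|A(x)|^2$, and let $u_y$ be the number $u$ of Lemma~\ref{L:deficit}(i) for the family $(v_e)_{e\to y}$. As $u_y\le a+s_y\le2$, that lemma gives $D_y^x\gtrsim u_y^{\max\{2,\rho\}}$. For large $C_0$ we conclude that
\[
|s_y-a|\le u_y\le0.01\quad(y\in\cY(x)),\qquad\big||A(x')|^2-a\big|\le0.01\quad(|x'-x|=1).
\]
Since $M(x)=1$, it follows that $a\ge0.99$, and (R1) and (R2) hold. If some tile at $x$ had both heavy and light incidences, Lemma~\ref{L:deficit}(ii) would give $\Delta_{x,j}\gtrsim1/k$, contrary to \eqref{E:small}. Every tile at $x$ covers $(x,*)$, and this point has exactly one heavy incidence. So (R3) holds.

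\emph{Positivity.} Let $y_0,y_1$ be twins with sites $x$ and $x'$, labeled so that the tile $j(x)$ placed at $x$ covers $y_0$. By (R3), the heavy incidence of $y_0$ is located at $x$, and that of $y_1$ at $x'$. In the difference
\[
(D_{y_0}+D_{y_1})-(D_{y_0}^x+D_{y_1}^{x'})
\]
the terms containing $|A|^p$ cancel, as do those containing $s_y$ and those of the two heavy incidences. Let $b_y$ be the sum of $v_e$ over the light incidences covering $y$. By Lemma~\ref{L:Phi}(iii), the difference is $O(Q^{-\ve}(b_{y_0}+b_{y_1}))$. On the other hand, Lemma~\ref{L:deficit}(i) gives $D_{y_0}^x\gtrsim b_{y_0}$ and $D_{y_1}^{x'}\gtrsim b_{y_1}$. Hence
\[
D_{y_0}+D_{y_1}\gtrsim b_{y_0}+b_{y_1}.
\]
The same lemma gives $D_y\gtrsim b_y$ for $y=(x,*)$. Now $\sum_{y\in\cY(x)}b_y\ge k\sum_{j\ne j(x)}\bar v_{x,j}$. Using Lemma~\ref{L:site}(ii) with $j_0=j(x)$, we arrive at
\[
E(x)\ge\theta\,(c-CQ^{-\ve})\sum_{j\ne j(x)}\bar v_{x,j}\ge0 .\qedhere
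\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tiling}]
Lemmas~\ref{L:sum} and~\ref{L:energy} give $\cO\le\cI$. So $\|P\|_{M_p}\le1$ by Proposition~\ref{P:ratio}.

Suppose that $\cW$ tiles the plane. By \eqref{E:match}, the part of a tiling in $\{1,\dots,R\}^2$ defines a packing. Let $B$ be the characteristic function of $\{0,\dots,R\}^2$, so that $A=1$ on $\{1,\dots,R\}^2$. By \eqref{E:spike},
\[
\cO\ge R^2\big(1+(2H-1)\theta\big),\qquad\cI\le(R+1)^2\big(1+(2H-1)\theta\big).
\]
Letting $R\to\infty$ gives $\|P\|_{M_p}=1$.

Suppose instead that a square of side $R$ cannot be tiled, and take any configuration. Let $x,x'$ be regular neighbors. Then $M(x)^2\ge|A(x')|^2\ge0.9M(x')^2$. So an incidence covering one of their common twins that is heavy for $x$ is also heavy for $x'$. Consequently each such twin not covered by $j(x)$ is covered by $j(x')$, and by \eqref{E:match} the two tiles match. It follows that every square of side $R$ contains a site that is not regular.

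By (R1), $M(x)\le2M(x')$ whenever $x$ is regular and $x'$ is a neighbor of $x$. Following a shortest path from any $x$ to a nonregular site $x_0$, we find $|x-x_0|\le2R$ and $M(x)\le4^RM(x_0)$. Hence, with constants independent of the configuration,
\[
\cO\lesssim\sum_xM(x)^p\le C_R\sum_{x_0\text{ not regular}}M(x_0)^p\le C_R\,\theta^{-2}(\cI-\cO).
\]
Therefore $\sup\cO/\cI<1$, and $\|P\|_{M_p}<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:undecidable}]
Let $p>2$ be rational. We may take $Q_0$ and $C_0$ to be fixed integers, so an admissible prime $Q$ can be found from $\cW$. The number $H$ is the maximum of an explicit semialgebraic function, defined over the real algebraic numbers. By Tarski's theorem it is an algebraic number that can be determined effectively. The same is then true of $\alpha$, $\beta$ and the coefficients of $P$. Theorems~\ref{T:tiling} and~\ref{T:Berger} now prove the periodic statement, with $n=2q+8$.

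For the statement on the line, put $\sigma(\xi)=P(\xi,2^{1/n}\xi,\dots,2^{(n-1)/n}\xi)$. The numbers $2^{i/n}$, $0\le i<n$, are linearly independent over $\mathbb Q$. Hence $\|\sigma\|_{M_p}=\|P\|_{M_p}$ by Lemma~\ref{L:transfer}(i).
\end{proof}

\section{Tensor powers}\label{S:tensor}

Tensor powers turn information about exact norms into information about orders of magnitude. We apply them first to the polynomials of the previous section.

\begin{proof}[Proof of Corollary~\ref{C:endpoint}]
Enumerate the sets of Wang tiles. For the $i$th set let $P$ be as in Theorem~\ref{T:tiling}, let $P_t$ be as in Lemma~\ref{L:power}, and put
\begin{equation}\label{E:sigmaW}
\sigma_i(\xi)=\sum_{t=1}^\infty t\,\vartheta(8^t\xi)\,P_t(8^t\xi).
\end{equation}
For $1<s<\infty$, Lemmas~\ref{L:power} and~\ref{L:local} show that the $t$th term has $M_s$ norm comparable to $t\|P\|_{M_s}^t$. It is obtained from $\sigma_i$ by multiplication with a dilate of a fixed bump. By \eqref{E:P} the series converges uniformly, and we see that $\sigma_i\in M_s$ if and only if $\|P\|_{M_s}<1$. For $p'<s<p$ this holds by \eqref{E:P} and interpolation. For $s=p$ it holds exactly when the $i$th set does not tile the plane.
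\end{proof}

We now take $d=0$, so that there is a single site, which we drop from the notation. A triple system of order $m$ is a system of tiles with $k=3$, $L=3m$ and $J\le3m$. Here $\lambda=m\theta=m/(3Q)$ and $A=B$.

\begin{Prop}\label{P:gap}
Let $\lambda\le1/6$. If the triple system is perfect, then $\|P\|_{M_p}^p\ge1-C\lambda^{1+\ve}$. If it is deficient and $\lambda$ is sufficiently small, then $\|P\|_{M_p}^p\le1-c\lambda$.
\end{Prop}

\begin{proof}
In the perfect case take $A=1$ and the packing given by $m$ disjoint triples. Then $\cI=1+(2H-1)\lambda$. Lemma~\ref{L:additive}, applied for each $z\in\Z_3$, and \eqref{E:spike} give $\cO=\cI+O(\lambda^{1+\ve})$. Now use Proposition~\ref{P:ratio}.

In the deficient case, normalize a configuration by
\[
\max\Big\{|A|^p,\ \frac1{3m}\sum_ys_y^\rho\Big\}=1 .
\]
Then $\cI\lesssim1$, and both $\sum_j\bar v_j$ and $\sum_j\bar v_j^{\,\rho}$ are at most $m$. So $X\le C\lambda^{1+\ve}$ by Lemma~\ref{L:site}(i). With $a=|A|^2$, let $D_y$ and $u_y$ be the left-hand side and the number $u$ in Lemma~\ref{L:deficit}(i), for the family $(v_e)_{e\to y}$. Then
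\[
\cI-\cO=\theta\Big(\frac13\sum_yD_y+\sum_j\Delta_j\Big)-X .
\]
By Proposition~\ref{P:ratio}, it suffices to show that $\sum D_y+\sum\Delta_j\ge\delta m$ for some $\delta>0$ depending only on $p$. Suppose this fails for a small $\delta$.

Call $y$ \emph{good} if $u_y<a/4$, and \emph{bad} otherwise. We always have $s_y\le a+u_y$. For bad $y$ this gives $a+s_y\le9u_y$, and so $D_y\gtrsim a^\rho+s_y^\rho$. For good $y$ it gives $s_y\le2a$. Hence
\[
3m\le\sum_y(a^\rho+s_y^\rho)\lesssim ma^\rho+\delta m .
\]
Thus $a\approx1$, and there are $O(\delta m)$ bad points. They lie in $O(\delta m)$ triples.

A good point is covered by exactly one incidence with $v_e>3a/4$, which we call heavy; the others have $v_e<a/4$. If a triple of good points has both heavy and other incidences, then $\Delta_j\gtrsim1$ by Lemma~\ref{L:deficit}(ii). So there are $O(\delta m)$ such triples. The triples of good points all of whose incidences are heavy are disjoint. A point that they miss is either bad or lies in one of the $O(\delta m)$ triples just counted. We obtain $m-O(\delta m)$ disjoint triples, which is impossible for small $\delta$.
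\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:hard}]
Apply Theorem~\ref{T:Petrank} to a formula of length $s$. We get a triple system of order $m\le s^{O(1)}$, and by taking disjoint copies we may assume that $m$ is large. Choose a prime $Q\in[C_1m,2C_1m]$, where $C_1$ is a large constant. By Proposition~\ref{P:gap} there are rational numbers $a_0,\kappa>0$, depending only on $p$, such that $\|P\|_{M_p}\ge a_0+3\kappa$ if the formula is satisfiable and $\|P\|_{M_p}\le a_0$ if it is not.

The polynomial $P$ has $n=2q+6$ variables and $m^{O(1)}$ coefficients, each of modulus at most $1$ by \eqref{E:P}. They can be computed from \eqref{E:T} to any inverse polynomial accuracy in polynomial time; for $H$ one maximizes a Lipschitz function over a grid. Multiply $P$ by a sufficiently large integer $S=m^{O(1)}$ and round the coefficients to Gaussian integers. Since the $M_p$ norm is dominated by the sum of the moduli of the coefficients, the resulting polynomial $P'$ satisfies $\|P'-SP\|_{M_p}\le\kappa S$.

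By Lemma~\ref{L:power}, $P_t'\in\cP_N$ with $N=(mt)^{C_2t}$ for a fixed integer $C_2$, and $P_t'$ can be written down in time $N^{O(1)}$. Put $\Lambda_t=(a_0+\kappa)^tS^t$. There is a constant $\gamma>0$ such that
\begin{equation}\label{E:gap}
\begin{aligned}
\|P_t'\|_{M_p}&\ge\tfrac12e^{\gamma t}\Lambda_t&&\text{if the formula is satisfiable,}\\
\|P_t'\|_{M_p}&\le\Lambda_t&&\text{otherwise.}
\end{aligned}
\end{equation}
An estimate within a factor less than $\frac12e^{\gamma t}$ thus decides satisfiability in time $(sN)^{O(1)}$.

For (a), take $t$ to be a large constant, so that $N=s^{O(1)}$. For (b), we may assume that $\delta<1$, and we take $t=\lceil s^{\delta/2}\rceil$. Then $\log N\lesssim t\log s$ and $\log\log N\ge\frac\delta2\log s$. Hence $N^{c/\log\log N}<\frac12e^{\gamma t}$ for small $c=c(p,\delta)$ and large $s$, while $(sN)^{O(1)}=2^{O(s^\delta)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:converse}]
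By Lemma~\ref{L:local}, computing $\cK(\sigma_P)$ estimates $\|P\|_{M_p}$ within a constant multiple of $\mathcal L(N)$. Apply Theorem~\ref{T:hard}, with a smaller $c$ in the second assertion.
\end{proof}

\begin{Remark}
Some multiplier theorems ask for the existence of an auxiliary object, such as an atomic decomposition, a weight or an interpolating family. These objects may be easy to check but hard to find. Such theorems have no converse either, unless $\mathrm{NP}=\mathrm{coNP}$. Indeed, suppose that $\|P\|_{M_p}$ is comparable, for $P\in\cP_N$, to the minimum of $\cK(P,w)$ over binary words $w$ of length $N^{O(1)}$, where $\cK(P,w)$ is computable in polynomial time. Take $t$ in \eqref{E:gap} to be a large constant. Then a formula is unsatisfiable exactly when $\cK(P_t',w)\le C\Lambda_t$ for some $w$, so unsatisfiability belongs to NP.
\end{Remark}

\end{document}
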